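# Rippling and the Nash–Kuiper theorem: the exponent 1/4 in every dimension

Claude

*Autonomous unpublished manuscript*

**Abstract** We prove that, for every $n$, a short immersion of a compact Riemannian $n$-manifold in $\mathbb R^{n+1}$ is a uniform limit of isometric immersions of class $C^{1,1/4}$, and likewise for embeddings. For domains in $\mathbb R^3$ we obtain every exponent less than $1/3$. The proof is an induction on dimension in which most of the rippling is done inside the hypersurface.

**AMS Classification** Primary: 53C42. Secondary: 57R40, 57R42

**Keywords** Isometric embedding, Nash–Kuiper theorem, Hölder exponent, rippling, convex integration

## 1 Introduction

The ripple lemma of Rourke and Sanderson [13] lengthens a submanifold by corrugating it in one direction after another. With enough care the lengths can be made exactly right, and this is the theorem of Nash and Kuiper [10, 12]. The price is a loss of regularity, and it is a long-standing problem to decide how much must be lost. We show that the loss is bounded independently of dimension. Everything rests on the "stretching lemma" stated below, which is proved in section 2 and applied in section 3.

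Manifolds and metrics are smooth, and manifolds may have boundary. Write $e$ for the Euclidean metric. An immersion $u$ of $(M,g)$ is *short* if $u^*e\le g$ and *isometric* if $u^*e=g$.

**Main Theorem** *Let $(M,g)$ be a compact Riemannian $n$-manifold and $u\colon M\to\mathbb R^{n+1}$ a short $C^1$ immersion. Then $u$ is a uniform limit of isometric immersions of class $C^{1,1/4}$. If $u$ is an embedding, these can be chosen to be embeddings.*

**Addendum** Define
$$\theta_3=\frac13,\qquad \theta_{N+1}=\frac1{5-4\theta_N}.$$
This sequence $\frac13,\frac3{11},\frac{11}{43},\dots$ decreases strictly to $\frac14$. *If $M$ is orientable and embeds smoothly in $\mathbb R^N$, where $N\ge3$, then $1/4$ can be replaced by any $\theta<\theta_N$.* In particular every $\theta<1/3$ is allowed for a compact domain in $\mathbb R^3$ with an arbitrary metric.

For example, the unit $n$-sphere has $C^{1,1/4}$ isometric embeddings in arbitrarily small balls of $\mathbb R^{n+1}$, and every flat $n$-torus has one in $\mathbb R^{n+1}$.

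The Nash–Kuiper theorem, which we shall use, is the Main Theorem with $C^1$ in place of $C^{1,1/4}$. Borisov [1] announced a local version for $\theta<1/(1+n+n^2)$. This was proved by Conti, De Lellis and Székelyhidi [4] and extended to compact manifolds by Cao and Székelyhidi [3]. The bound was raised to $1/5$ for surfaces in [5], to $1/(1+n^2-n)$ by Cao, Hirsch and Inauen [2], and to $1/(2n-1)$ by Inauen [8]. The last is the record listed in [9]. These exponents tend to zero with $1/n$, and ours is larger for every $n\ge3$. In the other direction, positively curved surfaces are rigid for $\theta>2/3$ (Borisov; see [4]). For the conjectured thresholds $1/3$ and $1/2$, see [7, 8].

### The model problem

Fix $k\le N$. We call the coordinates $x_1,\dots,x_k$ of $\mathbb R^N$ *active* and the others *parameters*. A *covector* is an expression $\alpha=\sum_{i\le k}\alpha_i\,dx_i$, and a *form* is a symmetric expression $D=\sum_{i,j\le k}D_{ij}\,dx_i\,dx_j$. The coefficients are smooth functions on all of $\mathbb R^N$, and products of covectors are symmetric products. Put
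$$dV=\sum_{i\le k}\partial_iV\,dx_i,\qquad L\alpha=\sum_{i\le k}d\alpha_i\,dx_i,\qquad S_H(V)=(dV)^2-2VH .$$
The symbol $\nabla$ denotes the derivative in all $N$ variables.

Suppose a hypersurface with second fundamental form $H$ is pushed a distance $V$ normally and by $W/2$ tangentially. To leading order its metric changes by $S_H(V)+LW$. This model comes from the work of Lewicka and Pakzad [11]; the version with general $H$ is that of Inauen and Lewicka [9].

We write $X=O(A;\lambda)$ if $|\partial^\gamma X|\le C_\gamma A\lambda^\gamma$ for every multi-index $\gamma$, including $\gamma=0$. Here $\lambda=(\lambda_1,\dots,\lambda_N)$, and a single number stands for a vector with equal entries. We think of $A$ as size and $\lambda$ as frequency. The constants implied in a conclusion by $O$ or $\lesssim$ may depend on those in the hypotheses, on $N$, on fixed exponents and on the number of steps taken, but on nothing else.

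Call $\Lambda$ *$k$-admissible* if the following holds for all $N\ge k$ and $K\ge1$. Given forms $D,H=O(1;1)$, there are a function $V$, a covector $W$, a form $E$ and a constant form $Q$ such that
$$S_H(V)+LW=D+Q+E,$$
$$E=O(K^{-1};K^\Lambda),\qquad \nabla^2V=O(K^{\Lambda-1/2};K^\Lambda),\qquad V,W,Q=O(K^{1/2};K^\Lambda),$$
and $Q$ depends on $D$ and $H$ only through their implied constants.

**Stretching lemma** *Put $\Lambda_3=3/2$ and $\Lambda_{k+1}=5/2-1/\Lambda_k$. For $k\ge3$, every $\Lambda>\Lambda_k$ is $k$-admissible.*

Note that $\theta_k=1/(2\Lambda_k)$ and $\Lambda_k<2$.

**Addenda**

(1) All our identities are preserved by *scaling by $(h,\nu)$*. This means passing to the coordinates $\nu_ix_i$, transforming all fields as tensors, dividing $V,\alpha,H$ by $h$, and dividing $D,W,Q,E$ by $h^2$. Take $h=\delta^{1/2}/\lambda$ and $\nu=\lambda$. Then the lemma applies to $D=O(\delta;\lambda)$ and $H=O(\delta^{1/2}\lambda;\lambda)$, with $\delta Q$ in place of $Q$. With $\lambda'=K^\Lambda\lambda$ it gives
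$$E=O(\delta/K;\lambda'),\qquad \nabla^2V=O(K^{-1/2}\delta^{1/2}\lambda';\lambda'),$$
$$V=O(K^{1/2}\delta^{1/2}/\lambda;\lambda'),\qquad W=O(K^{1/2}\delta/\lambda;\lambda').$$

(2) If the coefficients of $D$ are even functions on $\mathbb R^N$ and those of $H$ are odd, then $V$ and the coefficients of $W$ can be chosen odd.

## 2 The proof of the stretching lemma

A ripple laid across an earlier one picks up an error from its curvature, so each change of direction calls for a jump in frequency. This is why the exponent normally deteriorates with dimension.

We therefore do most of the rippling *horizontally*. The slices $x_k=\text{constant}$ are themselves hypersurfaces, and they can be rippled in the $x_k$-direction without changing $V$ at all. By induction this reduces the form $D$, up to a small error, to a single square $\alpha^2$. One jump in frequency then realises $\alpha^2$ vertically. The errors from the vertical move are fed back into the horizontal process, which carries on meanwhile.

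Write $D\approx D'$ if $D-D'=LW+Q$, where $Q$ is constant and depends on the fields only through their implied constants. The terms discarded in this way add up to the $W$ and $Q$ of the lemma, and we estimate them at the end of each construction. We use repeatedly the identity $L(V\alpha)=\alpha\,dV+VL\alpha$ and its consequence
$$S_H(v+V)=S_H(v)+S_{H+L\,dv}(V)+L(2V\,dv).\tag{2.1}$$

We begin with the vertical move. The covector $\alpha$ need not be closed. Overlapping plane waves with different frequency multipliers are familiar from the work of De Lellis and Székelyhidi on the Euler equations [6].

**Wave lemma** *Let $f=(f_1,\dots,f_N)$ with all $f_i\ge1$. Suppose that $\nabla\alpha=O(1;1)$ and $|\alpha_i|\lesssim f_i$ for $i\le k$. Then there are $V=O(1;f)$ and $W=O(\max f_i;f)$ such that*
$$(dV)^2+LW=\alpha^2+O(1;f).$$

**Proof** Choose an even smooth function $\chi$ supported in $(-1,1)^N$ with $\sum_{p\in\mathbb Z^N}\chi(x-p)^2=1$. There is a constant $R$ such that $|\alpha_j(x)-\alpha_j(p)|\le R/(2k)$ on the support of $\chi(x-p)$. For each index $I=(p,j,\pm)$ with $j\le k$, put
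$$\xi_I=\alpha(p)\pm R\,dx_j,\qquad b_I(x)=\chi(x-p)\Big(\frac1{2k}\pm\frac{\alpha_j(x)-\alpha_j(p)}{2R}\Big)^{1/2}.$$
Then $b_I=O(1;1)$, $\sum b_I^2=1$ and $\sum b_I^2\xi_I=\alpha$. Hence
$$\sum b_I^2\xi_I^2=\alpha^2+\sum b_I^2(\xi_I-\alpha)^2=\alpha^2+O(1;1).$$

Label the finitely many classes $(p\bmod2,j,\pm)$ by distinct positive integers, and let $m_I$ be the label of $I$. Distinct indices with overlapping supports have distinct labels. Define
$$V=\sum_I\frac{\sqrt2}{m_I}\,b_I\sin(m_I\,\xi_I\cdot x).$$
This is $O(1;f)$. It is the sum of the waves $\varphi=Fe^{\mathrm im\xi\cdot x}$, where $\xi=\xi_I$, $m=\pm m_I$ and $F=b_I/(\mathrm i\sqrt2\,m)$.

A wave and its conjugate contribute
$$2\,d\varphi\,d\bar\varphi=b_I^2\xi_I^2+(db_I)^2/m_I^2$$
to $(dV)^2$. These contributions add up to $\alpha^2+O(1;1)$.

Any other pair $\varphi,\varphi'$ with overlapping supports has $m+m'\ne0$ and $|\xi-\xi'|\lesssim1$. Put $\omega=m\xi+m'\xi'$. Then $m\xi$ and $m'\xi'$ differ from bounded multiples of $\omega$ by the bounded covectors $\pm mm'(\xi-\xi')/(m+m')$. It follows that
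$$d\varphi\,d\varphi'=e^{\mathrm i\omega\cdot x}(A\omega^2+B\omega+C),$$
where the function $A$, the covector $B$ and the form $C$ are $O(1;1)$ and are supported in the overlap. With $B'=dA-\mathrm iB$, direct calculation gives
$$L\big(e^{\mathrm i\omega\cdot x}(B'-\mathrm iA\omega)\big)=e^{\mathrm i\omega\cdot x}(A\omega^2+B\omega+LB').$$
So $d\varphi\,d\varphi'$ is $L$ of a covector which is $O(\max f_i;f)$, plus the form $e^{\mathrm i\omega\cdot x}(C-LB')=O(1;f)$. Each point lies in boundedly many supports. Sum over the pairs and take real parts. $\square$

Scaling gives the following version. Suppose that $|\alpha|\lesssim a$ and $\nabla\alpha=O(\sigma\nu;\nu)$, where $\sigma\le a$ and $\nu$ are numbers. Put $h=\sigma/\nu$ and $\mu=a/h$. Then
$$V=O(h;\mu),\qquad W=O(ah;\mu),\qquad (dV)^2+LW=\alpha^2+O(\sigma^2;\mu).\tag{2.2}$$

### Dimension three

Let $k=3$ and call the active coordinates $x,y,z$. At each step the $y$-direction rests, while the $z$-direction is folded into the $x$-direction by an explicit horizontal ripple. Then $x$ and $y$ change places.

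Let $s\ge1$ and put
$$\tau=(s^{-2},1,s^{-1}),\qquad f=(1,s^2,s,1),\qquad f'=(1,s^2,s^2,1),\qquad \nu=s^2f,\qquad h=s^{-4}.$$
A fourth entry applies to all the parameters. For $i\le3$ we have $f_i=s^2\tau_i$ and $h\nu_i=\tau_i$. Call $(D,H)$ *normalised* if $D=O(1;f)$ and $H_{ij}=O(f_if_j;f)$.

**Step lemma** *If $(D,H)$ is normalised, there are $V$ and $D'$ with $S_H(V)\approx D-D'$ and the following property. After scaling by $(h,\nu)$ and interchanging $x$ and $y$, we have $V=O(1;f)$ and $(D',H+L\,dV)$ is normalised.*

**Proof** We need some terminology.

- A function is *oscillating of size $A$* if it is a sum of boundedly many terms $Be^{\mathrm ims^2z}$, with $m$ a bounded nonzero integer and $B=O(A;f)$.
- A covector $\eta$ is *thin* if $\eta_i=O(\tau_i;f')$. It is *thin oscillating* if each $\eta_i$ is oscillating of size $\tau_i$.
- A form is *small* if its $ij$ coefficient is $O(\tau_i\tau_j;f')$. We write $D\sim D'$ if $D-D'$ is a small form plus $LW$ with $W=O(1;f')$.

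Thus $dy$ is thin, and a product of thin covectors is small. If $B=O(A;f)$, then $dB$ has coefficients $O(s^2A\tau_i;f)$.

We first remove oscillating terms by integration by parts, as in [2]. Given $Y$ oscillating of size $A$, define $Y^\flat$ by dividing each of its terms by $\mathrm ims^2$. Then $dY^\flat=Y\,dz+A\kappa$ with $\kappa$ thin oscillating. Applying $L$ to $\sum\eta_i^\flat\,dx_i$, and then to $Y^\flat dz$, gives
$$\eta\,dz\sim0\quad(\eta\text{ thin oscillating}),\qquad Y\,dz^2\sim0\quad(Y\text{ oscillating of size }1).\tag{2.3}$$

Next we reduce $D$ to a square. Put $G=D+C(dx^2+dz^2)$ with $C$ a large constant, and complete the square:
$$G=\alpha_0^2+G',\qquad \alpha_0=p\,dx+p_2\,dy+p_3\,dz.$$
Here $G'$ involves only $dy$ and $dz$, all coefficients are $O(1;f)$, $p\ge1$ and $G'_{33}\ge1+|G'_{23}|$. Put
$$b_\pm=(G'_{33}\pm G'_{23})^{1/2},\qquad \phi_+=s^2(z+y),\qquad \phi_-=2s^2(z-y),$$
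$$\psi=s^{-2}\big(b_+\sin\phi_++\tfrac12b_-\sin\phi_-\big).$$
Since $f_2=s^2$, the function $\psi$ is oscillating of size $s^{-2}$. We have $d\psi=q\,dz+\kappa$, where
$$q=b_+\cos\phi_++b_-\cos\phi_-,$$
$$\kappa=(b_+\cos\phi_+-b_-\cos\phi_-)\,dy+s^{-2}\big(\sin\phi_+\,db_++\tfrac12\sin\phi_-\,db_-\big).$$
The covector $\kappa$ is thin oscillating. Multiplying out shows that $q^2-G'_{33}$ is oscillating of size $1$, that $q\kappa-G'_{23}\,dy$ is thin oscillating, and that $q\psi$ is oscillating of size $s^{-2}$. Since $G'_{22}\,dy^2$ is small, (2.3) gives $(d\psi)^2\sim G'$.

The covectors $\psi\,dp$, $\psi\,dp_2$ and $\psi\,dp_3$ are thin oscillating, so
$$2\alpha_0\,d\psi\sim-2\psi L\alpha_0\sim-2\psi\,dp\,dx .$$
To cancel this term put $\eta=\psi\,dp/p$ and $\alpha=\alpha_0+d\psi+\eta$. Then $\eta$ and $(p_3+q)\eta$ are thin oscillating, and
$$\alpha^2-(\alpha_0+d\psi)^2=2\psi\,dp\,dx+2(p_3+q)\eta\,dz+\eta\,(2p_2\,dy+2\kappa+\eta)\sim2\psi\,dp\,dx .$$
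Altogether $\alpha^2\sim G$.

Now scale by $(h,\nu)$. The coefficients of $\alpha$ become $\alpha_i/\tau_i$, and those of $H$ become $hH_{ij}/(\tau_i\tau_j)$. So $H$ becomes $O(1;1)$, as does every small form.

The covector $\alpha$ is the sum of $\alpha_0$, $q\,dz$ and a thin covector. Since $\nu=s^2f$, each derivative of $\alpha_0$ in the new coordinates gains a factor $s^{-2}\le\tau_i$. Since $\nu\ge sf'$, each derivative of $q$ gains a factor $s^{-1}=\tau_3$. Hence after scaling $\nabla\alpha=O(1;1)$ and $|\alpha_i|\lesssim1/\tau_i$.

Apply the wave lemma with $\tilde f=(s^2,1,s,1)$. It gives $V=O(1;\tilde f)$ with $S_H(V)\approx D+O(1;\tilde f)$, and then $(H+L\,dV)_{ij}=O(\tilde f_i\tilde f_j;\tilde f)$. Interchanging $x$ and $y$ turns $\tilde f$ into $f$. $\square$

**Proof of the stretching lemma for $k=3$** The given pair $D,H=O(1;1)$ is normalised. Fix an integer $P\ge1$ and define $s$ by $K=s^{4P}$. Apply the step lemma $2P$ times, each time in the coordinates left by the previous step. Let $v$ be the sum of the resulting functions $V_1,\dots,V_{2P}$. By (2.1), $S_H(v)\approx D-D_{2P}$, where $D_{2P}$ is the last remainder.

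After $j$ steps, functions have been divided by $s^{-4j}$ and each coordinate has been multiplied by at most $s^{3j+1}$. For even $j$, each active coordinate has been multiplied by exactly $s^{3j}$. So in the original coordinates
$$V_j=O(s^{-4j};s^{3j+3}),\qquad D_{2P}=O(s^{-4P};s^{6P+2}),\qquad \nabla^2v=O(s^{4P+6};s^{6P+3}).$$

Each $W$ and $Q$ discarded in the step lemma has size at most $s^2$ in the coordinates in which it arises. Returning to the original coordinates does not increase this size. The terms discarded in (2.1) have size at most $1$. All of these have frequency at most $s^{6P+3}$, and $s^2\le K^{1/2}$.

Thus $3/2+3/(2P)$ is $3$-admissible for every $P$. Any number larger than an admissible one is admissible, so this case is complete. $\square$

### The inductive step

Let $k\ge4$ and suppose that $\Lambda'\in[1,2]$ is $(k-1)$-admissible. We shall show that every $\Lambda>5/2-1/\Lambda'$ is $k$-admissible. Letting $\Lambda'$ decrease to $\Lambda_{k-1}$ then proves the lemma. Note that any such $\Lambda$ exceeds $\Lambda'$.

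The horizontal ripples are stored in a covector which is close to a large multiple of $dx_k$. Fix $\rho\ge1$ and $\bar\delta>0$, and put $a=\rho^{10}\bar\delta^{1/2}$. For $\delta\le\bar\delta$, say that $(\alpha,D)$ is *at level $(\delta,\lambda)$* if $\alpha=a\,dx_k+\beta$ and
$$\beta=O(\rho^3\bar\delta^{1/2};\lambda),\qquad \nabla\beta=O(\delta^{1/2}\lambda;\lambda),\qquad D=O(\delta;\lambda).$$
These conditions remain true if $\lambda$ is increased.

**Carrier lemma** *If $(\alpha,D)$ is at level $(\delta,\lambda)$, then there is a pair $(\alpha',D')$ at level $(\delta/\rho,\rho^{\Lambda'}\lambda)$ with $\alpha'^2+D'\approx\alpha^2+D$.*

**Proof** Put $\lambda'=\rho^{\Lambda'}\lambda\le\rho^2\lambda$. Delete the terms involving $dx_k$ from $D$ and $L\alpha$, and treat $x_k$ as a parameter. Apply addendum (1), with $k-1$ active variables and $K=\rho$, to the resulting pair of forms. This gives $V$, $W$, $E$ and a constant form $\delta Q$.

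Now make $x_k$ active again, and set
$$T=(dV)^2-2VL\alpha+LW-D-\delta Q .$$
We have $dV=O(\rho^3\delta^{1/2};\lambda')$ and $T=O(\rho^6\delta;\lambda')$. The part of $T$ not involving $dx_k$ is $E=O(\delta/\rho;\lambda')$. Hence $T=E+\zeta\,dx_k$ for a covector $\zeta=O(\rho^6\delta;\lambda')$. Define
$$\eta=-\frac{\zeta}{2a},\qquad \alpha'=\alpha+dV+\eta,\qquad D'=-E-\eta\,(2\beta+2\,dV+\eta).$$
Using $2\alpha\,dV=L(2V\alpha)-2VL\alpha$, we find
$$\alpha'^2+D'=\alpha^2+D+\delta Q+L(2V\alpha-W).\tag{2.4}$$

Now $\eta=O(\rho^{-4}\delta\bar\delta^{-1/2};\lambda')$, while $\beta$, $dV$ and $\eta$ are all $O(\rho^3\bar\delta^{1/2};\lambda')$. So $D'=O(\delta/\rho;\lambda')$. Finally $\nabla\beta$, $\nabla dV$ and $\nabla\eta$ are all $O((\delta/\rho)^{1/2}\lambda';\lambda')$, as required. $\square$

We group the applications of this lemma into *rounds*, each followed by one vertical move. The errors from that move have too high a frequency to be included at the start of the next round. However, they are also small enough to wait, and we add them when a fraction $t$ of that round has passed.

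Choose positive integers $l<J$ such that $t=l/J$ satisfies
$$\Lambda\ge\frac32+t+\frac{20}J,\qquad \Gamma:=\Lambda-(1-t)\Lambda'\ge\frac12+t+\frac{10}J.\tag{2.5}$$
This is possible with $J$ large and $t$ close to $1-1/\Lambda'$, because at that value of $t$ and $J=\infty$ both inequalities read $\Lambda\ge5/2-1/\Lambda'$. Note that $t\Lambda'\le\Gamma\le\Lambda$.

Put $r=\rho^J$, and for $j\ge-1$ put
$$\delta_j=r^{-j},\qquad \lambda_j=r^{j\Lambda},\qquad a_j=\rho^{10}\delta_j^{1/2},\qquad h_j=r^{-t}\delta_{j+1}^{1/2}/\lambda_{j+1},\qquad \mu_j=a_j/h_j .$$
By (2.5),
$$\mu_j=\rho^{10}r^{t+1/2}\lambda_{j+1}\le r^\Gamma\lambda_{j+1}.$$
Both $\mu_j$ and $a_j\mu_j$ are nondecreasing in $j$ and at least $1$.

Given $D,H=O(1;1)$, we construct $v_j$, $D_j$, $R_j$ for $j\ge0$ such that $S_H(v_j)\approx D-D_j-R_j$ and
$$D_j=O(\delta_j;\lambda_j),\qquad R_j=O(r^{-t}\delta_j;r^\Gamma\lambda_j),\qquad \nabla^2v_j=O(a_{j-1}\mu_{j-1};\mu_{j-1}).$$
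Start with $v_0=0$, $D_0=D$ and $R_0=0$, and suppose that stage $j$ has been reached.

*The horizontal round.* Take $\bar\delta=\delta_j$. The pair $(a_j\,dx_k,D_j)$ is at level $(\delta_j,\lambda_j)$. After $l$ applications of the carrier lemma we have a pair at level $(r^{-t}\delta_j,r^{t\Lambda'}\lambda_j)$, and hence at level $(r^{-t}\delta_j,r^\Gamma\lambda_j)$. Adding $R_j$ to the form leaves it at this level.

After $J-l$ further applications we have a pair $(\alpha_j,D_{j+1})$ at level $(\delta_{j+1},\lambda_{j+1})$. Since $a_j^2\,dx_k^2$ is constant,
$$D_j+R_j\approx\alpha_j^2+D_{j+1}.$$

*The vertical move.* Apply (2.2) to $\alpha_j$ with
$$a=a_j,\qquad \sigma=r^{-t/2}\delta_{j+1}^{1/2},\qquad \nu=r^{t/2}\lambda_{j+1}.$$
We obtain $V_j=O(h_j;\mu_j)$ with $(dV_j)^2\approx\alpha_j^2+O(r^{-t}\delta_{j+1};\mu_j)$.

The interaction with the earlier curvature is $V_j(H+L\,dv_j)$. It has frequency $\mu_j$ and size
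$$h_ja_{j-1}\mu_{j-1}=a_{j-1}^2\,\frac{h_j}{h_{j-1}}=\rho^{20}r^{3/2-\Lambda}\delta_{j+1}\le r^{-t}\delta_{j+1},$$
again by (2.5). Therefore
$$S_{H+L\,dv_j}(V_j)\approx\alpha_j^2-R_{j+1},\qquad R_{j+1}=O(r^{-t}\delta_{j+1};r^\Gamma\lambda_{j+1}).$$
Put $v_{j+1}=v_j+V_j$. By (2.1), and since $\nabla^2V_j=O(a_j\mu_j;\mu_j)$, we have reached stage $j+1$.

Stop after a fixed number $P\ge20$ of rounds, having chosen $\rho$ so that $K=r^P$. Every frequency which occurs is at most $r^\Lambda K^\Lambda$. The error $D_P+R_P$ has size $K^{-1}$, and $\nabla^2v_P$ has size
$$a_{P-1}\mu_{P-1}=\rho^{20}r^{1+t}K^{\Lambda-1/2}\le r^\Lambda K^{\Lambda-1/2}.$$

The discarded terms are the constants $a_j^2\,dx_k^2$ and those displayed in (2.1), (2.2) and (2.4). They, and $v_P$, have size at most $\rho^{20}\le K^{1/2}$. Hence $(1+1/P)\Lambda$ is $k$-admissible. Since $P$ is arbitrarily large and $\Lambda$ was any number exceeding $5/2-1/\Lambda'$, the stretching lemma is proved. $\square$

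**Proof of addendum (2)** If $\alpha$ has even coefficients, then the function $V$ of the wave lemma is odd, because the indices $(p,j,\pm)$ and $(-p,j,\pm)$ have the same $\xi_I$ and $m_I$.

In the step lemma $\psi$ is odd, so $\alpha$ is even. In the carrier lemma, if $\alpha$ is even then $L\alpha$ is odd, so by induction $V$ and $W$ are odd and $\alpha'$ is even. At each step, replace the discarded covector by its odd part and the remainder by its even part. This preserves the identities and the estimates. So all remainders stay even and all background forms $H+L\,dv$ stay odd. $\square$

## 3 Isometric immersions and the Main Theorem

We now iterate the stretching lemma with $K$ fixed. The smoothing argument is that of [4], and the passage from the model to the actual metric is of the kind used in [9]. Because our exponent stays above $1/4$ in every dimension, we can solve the model problem on a Euclidean space containing $M$ and restrict the solution. No patching of charts is needed.

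Suppose first that $M$ is orientable and lies in $\mathbb R^N$, with $N\ge3$, and let $0<\theta<\theta_N$. Choose an $N$-admissible $\Lambda>\Lambda_N$ and $c\in(1/2,1)$ with $\theta\Lambda<c/2$.

After a slight shrinking and smoothing, the given immersion is smooth and strictly short. If $M$ has boundary, attach a small collar to obtain a compact $M'\subset\mathbb R^N$ over which $g$ and the immersion extend with the same properties. Otherwise put $M'=M$.

Let $M_t$ be the set of points of $M'$ within Euclidean distance $t$ of $M$. We use only $t\le t_0$, where $t_0$ is so small that the nearest-point projection $\pi$ onto $M'$ is smooth near $M_{t_0}$. Derivatives on $M'$ are taken in a fixed finite atlas, and fields on $\mathbb R^N$ are restricted to $M'$ without change of notation. Constants may depend on $M'$ and $g$. Only those written $C_K$ depend on $K$.

Given a constant form $Q$ on $\mathbb R^N$, call a smooth map $u$ to $\mathbb R^{n+1}$ *$(\delta,\lambda)$-good* if
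$$|u^*e-(g-\delta Q)|\le\delta,\qquad |\nabla^2u|\le\delta^{1/2}\lambda .$$

**Iteration lemma** *There are $K>1$, $Q$ and $\delta_*>0$ with the following property. Suppose that $\delta\le\delta_*$, $\lambda\ge\delta^{-1/2}$, $t+4/\lambda\le t_0$, and that $u$ is $(\delta,\lambda)$-good on $M_{t+4/\lambda}$. Then there is a $(K^{-c}\delta,K^\Lambda\lambda)$-good map $u'$ on $M_t$ with*
$$\lambda|u'-u|+|du'-du|\le C_K\delta^{1/2}.$$

**Proof** Put $\delta'=K^{-c}\delta$. Assume for the moment only that $|Q|\le K^c$ and that $\delta(1+|Q|)$ is small. In particular $g/2\le u^*e\le2g$.

Convolve $U=u\circ\pi$ with an even mollifier $\varphi$ supported in the ball of radius $1/\lambda$, and let $\tilde u$ be the restriction of the result to $M_{t+2/\lambda}$. Since $|\nabla^2U|\lesssim\delta^{1/2}\lambda$, we have
$$\lambda|\tilde u-u|+|d\tilde u-du|\lesssim\delta^{1/2},\qquad \nabla^2\tilde u=O(\delta^{1/2}\lambda;\lambda).$$

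The standard commutator estimate [4] says that
$$(AB)*\varphi-(A*\varphi)(B*\varphi)=O(\lambda^{-2}\|A\|_{C^1}\|B\|_{C^1};\lambda).$$
Applied to the first derivatives of $U$, it gives $(U*\varphi)^*e=(U^*e)*\varphi+O(\delta;\lambda)$. Moreover $U^*e$ is within $C\delta$ of $\pi^*(g-\delta Q)$. The latter has bounded derivatives of all orders, so mollifying it changes it by $O(\lambda^{-2};1)$. As $\lambda^{-2}\le\delta$, we obtain
$$D:=g-(\delta+\delta')Q-\tilde u^*e=O(\delta;\lambda).$$

The map $\tilde u$ is an immersion of an orientable manifold, so it has a unit normal $\mathbf n$. Both $d\mathbf n$ and the second fundamental form $H=-d\tilde u\cdot d\mathbf n$ are $O(\delta^{1/2}\lambda;\lambda)$. Pull $D$ and $H$ back by $\pi$ and cut them off at distance $1/\lambda$ from $M_t$. This extends them from $M_t$ to $\mathbb R^N$ with the same type of bounds.

The implied constants so far are independent of $K$ and $Q$. Let $Q$ be the form which the stretching lemma, with $k=N$, provides for these constants. Since $|Q|\lesssim K^{1/2}$ and $c>1/2$, our two assumptions hold once $K$ is large and then $\delta_*$ is small.

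Take $V$, $W$ and $E$ from addendum (1). Let $Y$ be the vector field tangent to $\tilde u$ such that $Y\cdot d\tilde u=W/2$, and define
$$u'=\tilde u+V\mathbf n+Y .$$
For $i\le2$ we have
$$|\nabla^iV|\le C_K\delta^{1/2}\lambda^{i-1},\qquad |\nabla^iY|\le C_K\delta\lambda^{i-1}.$$
This gives the stated bound on $u'-u$.

The metric $u'^*e-\tilde u^*e$ is the sum of three terms.

- The term $2\,d\tilde u\cdot d(V\mathbf n)$ equals $-2VH$.
- The term $2\,d\tilde u\cdot dY$ differs from $LW$ by at most $C|W|(1+|\nabla^2\tilde u|)\le C_K\delta^{3/2}$. To see this, differentiate $Y\cdot d\tilde u=W/2$ in a chart.
- The term $|d(V\mathbf n+Y)|^2$ differs from $(dV)^2$ by at most $C_K\delta^{3/2}$, because $|V\,d\mathbf n+dY|\le C_K\delta$.

Since $S_H(V)+LW=D+\delta Q+E$, it follows that
$$|u'^*e-(g-\delta'Q)|\le CK^{-1}\delta+C_K\delta^{3/2}.$$
Differentiating $u'$ twice gives
$$|\nabla^2u'|\le CK^{\Lambda-1/2}\delta^{1/2}\lambda+C_K\delta\lambda .$$
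Because $c<1$, we can fix $K$ large and then $\delta_*$ small so that the right-hand sides are at most $K^{-c}\delta$ and $K^{\Lambda-c/2}\delta^{1/2}\lambda$ respectively. $\square$

**Proof of the Main Theorem and its addendum** Choose $\delta_0\le\delta_*$ so small that the given immersion is strictly short for the metric $g-\delta_0Q$ on $M'$. By the Nash–Kuiper theorem it can be uniformly approximated by $C^1$ isometric immersions for this metric. Smooth one of these. We obtain a map $u_0$, as close as we please to the given immersion, which is $(\delta_0,\lambda_0)$-good for all large $\lambda_0$.

Put $\delta_q=K^{-cq}\delta_0$ and $\lambda_q=K^{\Lambda q}\lambda_0$. Take $\lambda_0\ge\delta_0^{-1/2}$ so large that $\sum4/\lambda_q\le t_0/2$. The iteration lemma gives $(\delta_q,\lambda_q)$-good maps $u_q$, all defined on $M_{t_0/2}$. Interpolating between the bounds on first and second derivatives,
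$$\|u_{q+1}-u_q\|_{C^{1,\theta}}\le C_K\,\delta_q^{1/2}\lambda_q^\theta .$$
This is summable because $\theta\Lambda<c/2$. The limit $u_\infty$ is of class $C^{1,\theta}$ and is isometric for $g$. Furthermore
$$|u_\infty-u_0|\le C_K\delta_0^{1/2}/\lambda_0,\qquad |du_\infty-du_0|\le C_K\delta_0^{1/2}.$$

If the given map is an embedding, we can take $u_0$ to be an embedding too. Since $u_0^*e\ge g/2$, the second estimate shows, for small $\delta_0$, that $u_\infty$ is injective on balls of a radius which depends on $u_0$ but not on $\lambda_0$. The first estimate then makes $u_\infty$ injective on $M$ when $\lambda_0$ is large.

This proves the addendum. Every compact manifold embeds in some $\mathbb R^N$, and $\theta_N>1/4$, so it also proves the theorem when $M$ is orientable.

If $M$ is not orientable, let $\hat M$ be its orientation cover, with covering involution $\iota$. Choose embeddings $A$ of $\hat M$ and $B$ of $M$ in Euclidean spaces, and regard $B$ as a function on $\hat M$. Then
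$$p\mapsto\big(A(p)-A(\iota p)\big)\otimes\big(1,B(p)\big)$$
embeds $\hat M$ in some $\mathbb R^N$ so that $\iota$ becomes $x\mapsto-x$. Any collar is attached before taking the cover.

The constant form $Q$ descends to $M$, so we can construct $u_0$ on $M$ and lift it. Run the iteration on $\hat M$ using even cut-offs. Then $D$ is even, while $\mathbf n$ and $H$ are odd. By addendum (2) to the stretching lemma we can take $V$ and $W$ odd, which makes $V\mathbf n$ and $Y$ invariant under $\iota$. So every $u_q$ descends to $M$, and the argument finishes as before. $\square$

**Final remarks** We have not determined the threshold between flexibility and rigidity. The number $1/4$ arises from the fixed point $\Lambda=2$ of the recursion $\Lambda\mapsto5/2-1/\Lambda$, and we do not claim that it is sharp. For orientable surfaces the addendum gives the range $\theta<1/3$, already obtained for planar domains in [2].

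For a closed manifold our exponent is governed by the dimension of a Euclidean space containing it. Thus the $3$-sphere receives $\theta<3/11$, although a $3$-ball receives $\theta<1/3$. It would be interesting to remove this discrepancy, and more so to know whether $1/3$ can be reached in every dimension.

## References

[1] **Yu F Borisov**, *$C^{1,\alpha}$-isometric immersions of Riemannian spaces*, Dokl. Akad. Nauk SSSR 163 (1965) 11–13

[2] **W Cao**, **J Hirsch**, **D Inauen**, *A Nash–Kuiper theorem for isometric immersions beyond Borisov's exponent*, arXiv:2503.13867

[3] **W Cao**, **L Székelyhidi Jr**, *Global Nash–Kuiper theorem for compact manifolds*, J. Differential Geom. 122 (2022) 35–68, arXiv:1906.08608

[4] **S Conti**, **C De Lellis**, **L Székelyhidi Jr**, *h-principle and rigidity for $C^{1,\alpha}$ isometric embeddings*, Abel Symp. 7, Springer (2012) 83–116, arXiv:0905.0370

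[5] **C De Lellis**, **D Inauen**, **L Székelyhidi Jr**, *A Nash–Kuiper theorem for $C^{1,\frac15-\delta}$ immersions of surfaces in 3 dimensions*, Rev. Mat. Iberoam. 34 (2018) 1119–1152

[6] **C De Lellis**, **L Székelyhidi Jr**, *Dissipative continuous Euler flows*, Invent. Math. 193 (2013) 377–407

[7] **M Gromov**, *Geometric, algebraic, and analytic descendants of Nash isometric embedding theorems*, Bull. Amer. Math. Soc. 54 (2017) 173–245

[8] **D Inauen**, *Flexibility of codimension one $C^{1,\theta}$ isometric immersions*, arXiv:2603.08382

[9] **D Inauen**, **M Lewicka**, *Flexibility for the Monge–Ampère system implies flexibility for isometric immersions into Riemannian manifolds*, arXiv:2611.24712

[10] **N H Kuiper**, *On $C^1$-isometric imbeddings I, II*, Indag. Math. 17 (1955) 545–556 and 683–689

[11] **M Lewicka**, **M R Pakzad**, *Convex integration for the Monge–Ampère equation in two dimensions*, Anal. PDE 10 (2017) 695–727

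[12] **J Nash**, *$C^1$ isometric imbeddings*, Ann. of Math. 60 (1954) 383–396

[13] **C Rourke**, **B Sanderson**, *The compression theorem II: directed embeddings*, Geom. Topol. 5 (2001) 431–440
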